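\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GG}{\Gamma\backslash G}

\begin{document}

\title{Lower bounds for the mass of Maass cusp forms on open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be a noncompact hyperbolic surface of finite area and let $\omega\subset Y$ be a nonempty open set. We prove that every square integrable Laplace eigenfunction on $Y$ has at least a fixed proportion of its mass in $\omega$, whatever its eigenvalue. For compact surfaces this is a theorem of Dyatlov and Jin. With cusps, it was known for Hecke eigenfunctions, and in general only for a suitably chosen bounded set $\omega$.
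\end{abstract}

\section{Introduction}
Let $Y=\Gamma\backslash\mathbb{H}$ be a hyperbolic surface of finite area, where $\Gamma\subset PSL(2,\R)$ may have elliptic elements. Let $\phi\in L^2(Y)$ satisfy
\[
\triangle\phi=-(\tfrac14+\tau^2)\phi,\qquad \|\phi\|_{L^2(Y)}=1.
\]
If $Y$ has cusps and $\tau$ is real, then $\phi$ is a Maass cusp form.

The geodesic flow on $Y$ is chaotic, so $|\phi|^2$ should spread over the whole surface as $\tau$ grows. In particular, no open set should be asymptotically empty. Dyatlov and Jin \cite{DJ} proved this for compact $Y$ by means of the fractal uncertainty principle of \cite{BD}; see \cite{DJN} for variable curvature. We settle the case of surfaces with cusps. Throughout, $A\ll B$ stands for $|A|\le CB$, subscripts show what $C$ may depend on, and $A\asymp B$ stands for $A\ll B\ll A$.

\begin{thm}\label{main}
Let $Y$ be a noncompact hyperbolic surface of finite area and let $\omega\subset Y$ be nonempty and open. Then every normalized eigenfunction $\phi\in L^2(Y)$ satisfies
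\begin{equation}\label{goal}
\int_\omega|\phi|^2\,dA\gg_{Y,\omega}1.
\end{equation}
In particular, every vague limit of the measures $|\phi|^2dA$ has full support.
\end{thm}

The proof uses compactness and gives no value for the constant. Two examples show what the bound depends on.
\begin{enumerate}
\item It depends on the geometry. On the round sphere, the highest weight spherical harmonics are exponentially small away from the equator.
\item Unlike the bound of \cite{DJ}, it fails for approximate eigenfunctions, however accurate. Take $0\ne\psi\in C_c^\infty(1,2)$ and consider $f=y^{1/2+i\tau}\psi(M^{-1}\log y)$ in a cusp. Then $\|(\triangle+\frac14+\tau^2)f\|\ll\tau M^{-1}\|f\|$, but $f$ vanishes on any given compact set once $M$ is large.
\end{enumerate}

For Hecke eigenfunctions on the modular surface, (\ref{goal}) follows from the equidistribution theorem of Lindenstrauss \cite{Li} and Soundararajan \cite{So}. Theorem \ref{main} also covers arbitrary elements of the eigenspaces, as well as nonarithmetic examples such as the odd cusp forms of Hecke triangle groups.

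Without Hecke operators, the strongest earlier result we know is due to Cohen, Li and Tao \cite{CLT}. They prove (\ref{goal}) for \emph{some} bounded open set, so that the mass cannot escape completely into the cusps.\footnote{A lower bound for Fourier coefficients in \cite[\S6]{Ju} would also exclude complete escape. We do not use it, since we could not verify that the decay estimate for the weight function there is uniform in $\tau$.} This does not reduce the problem to \cite{DJ}. That argument needs every horocycle arc of a fixed length to meet $\omega$, which makes certain sets porous at all scales. An arc lying high in a cusp misses a bounded $\omega$, and most of the mass might lie there.

The Fourier coefficients in our proof also appear in the method Jung \cite{Ju} used to bound nodal intersections. He expands $\phi$ in a Fourier series on geodesic circles. He then shows that $\Gamma$-periodicity fixes the mean square of the coefficients, even at indices of size $\tau$, and converts this into a lower bound by Parseval's theorem. We let the center of the circles vary. Periodicity then gives every coefficient the same total mass, and the coefficients of index $o(\tau)$ distribute it over $Y$ as $\phi$ does (Lemma \ref{marginal}). From these coefficients we build two functions along horocycles which are nearly Fourier transforms of each other (Lemma \ref{fourier}). If (\ref{goal}) failed, both would be too concentrated.

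When some mass stays in $Y$, we pass to a limit and obtain a nonzero tempered distribution. Its Fourier transform vanishes on an interval, and its support has gaps at infinitely many scales. This contradicts Beurling's gap theorem, and porosity at every scale is not needed. Some of the gaps come from $\omega$. The others come from the cusps, where a geodesic spends little of its time turning around. This argument, in Section \ref{partial}, is the main new step.

When all the mass escapes, the contradiction is already a consequence of \cite{CLT}. We give a proof in Sections \ref{excursions} and \ref{complete} to keep the paper self-contained.

Several other ingredients have precedents. Lifting $|\phi|^2$ by raising operators goes back to Zelditch \cite{Ze} and Wolpert \cite{Wo}, and localized vectors are used systematically in \cite{NV}. Comparing forward and backward trajectories over times of order $\log\tau$ is the idea of \cite{An,AN,DJ}, and a Beurling--Malliavin uniqueness theorem underlies \cite{BD}. Our count of cusp excursions follows \cite{ELMV}, and the use of additive energy in an uncertainty principle comes from \cite{DZ}.

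\section{Uncertainty principles}
We write $\hat f(\xi)=(2\pi)^{-1/2}\int f(x)e^{ix\xi}dx$. For $X\subset\R$, let $|X|$ be its Lebesgue measure and $X(\delta)$ its closed $\delta$-neighborhood.

\begin{lem}\label{beurling}
Let $D$ be a tempered distribution whose Fourier transform vanishes on an open interval. Suppose that, for some open interval $I$, $D$ vanishes on $e^kI$ for infinitely many positive integers $k$. Then $D=0$.
\end{lem}
\begin{proof}
Beurling's gap theorem \cite[Ch.~VII.A]{Ko} is the following statement. Let $0<a_1<b_1<a_2<\cdots$ with $\sum(b_n-a_n)^2/a_n^2=\infty$. If a finite complex measure vanishes on every $(a_n,b_n)$ and its Fourier transform vanishes on an interval, then the measure is zero.

After shrinking $I$ and reflecting, we may assume $I=(a,b)$ with $0<a<b<ea$. Let $\psi\in C_c^\infty(-1,1)$, and let $\theta\ne0$ be a Schwartz function with $\hat\theta$ supported close to $0$. The theorem applies to the integrable function $\theta\cdot(D*\psi)$, which therefore vanishes. As $\theta$ is analytic and $\psi$ is arbitrary, $D=0$.
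\end{proof}

For bounded $X$, let $K(X,\delta)$ be the least constant such that
\[
\|f*f\|_2^2=2\pi\|\hat f\|_4^4\le K(X,\delta)\,\delta\,\|f\|_2^4
\]
for all $f\in L^2$ supported in $X(\delta)$. It does not change when $X$ and $\delta$ are dilated by the same factor.

\begin{lem}\label{energy}
The following hold.
\begin{itemize}
\item[\rm1.] If $X$ is covered by $N$ intervals of length $\delta$, then $K(X,\delta)\ll N$.
\item[\rm2.] $K(X_1\cup\dots\cup X_N,\delta)\le N^2\max_jK(X_j,\delta)$.
\item[\rm3.] If $\delta\le\delta'$, then $K(X,\delta)\ll K(X,\delta')\sup_IK(X\cap I,\delta)$, where $I$ runs over the intervals of length $\delta'$.
\item[\rm4.] If $f$ is supported in $X$, then $\|\hat f\|_{L^2(Z)}\le(\delta|Z|K(X,\delta))^{1/4}\|f\|_2$ for every measurable $Z$.
\end{itemize}
\end{lem}
\begin{proof}
Part 1 follows from $\|f*f\|_2\le\|f\|_1\|f\|_2$. Part 2 follows from the triangle inequality for $\|\hat f\|_4$, and part 4 from H\"older's inequality.

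For part 3, call the supremum $K_0$ and put $I_n=[n\delta',(n+1)\delta')$. Write $f=\sum f_n$, where the $f_n$ have disjoint supports and $f_n$ is supported in $(X\cap I_n)(\delta)$. Let $a_n=\|f_n\|_2$. Cauchy--Schwarz on the Fourier side gives $\|f_n*f_{n'}\|_2^2\le K_0\delta a_n^2a_{n'}^2$. Since $f_n*f_{n'}$ is supported within $4\delta'$ of $(n+n')\delta'$,
\[
\|f*f\|_2^2\ll K_0\delta\sum_k\Big(\sum_{n+n'=k}a_na_{n'}\Big)^2.
\]
Testing the definition of $K(X,\delta')$ on $\sum a_n1_{I_n}$ bounds the sum over $k$ by $O(K(X,\delta')\|f\|_2^4)$.
\end{proof}

The next lemma improves on part 1 for a curved copy of a periodic set.

\begin{lem}\label{curved}
Let $A\ge1$, $\delta=A^{-1/10}$ and $\theta\ge\delta$. Let $I$ be an interval of length $O(A^{3/5})$, and let $\zeta\in C^2(I)$ be real with $|\zeta'|\asymp1$ and $|\zeta''|\asymp A^{-1}$. Let $Z$ be a $1$-periodic set which is covered modulo $1$ by $\theta/\delta$ intervals of length $\delta$. If $X(\delta)\subset I$ and $\zeta(X)\subset Z$, then
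\[
K(X,\delta)\ll\theta^2A^{7/10}.
\]
\end{lem}
\begin{proof}
Put $\Omega=X(\delta)$. After thickening $Z$ by $O(\delta)$ we may assume $\zeta(\Omega)\subset Z$. We claim that
\begin{equation}\label{overlap}
|\Omega\cap(\Omega-d)|\ll\theta^2A^{3/5}\qquad\text{for }|d|\ge A^{2/5}.
\end{equation}
We may assume $|d|\ll A^{3/5}$. Use $z=\zeta(x)$ as the variable and put $\psi(z)=\zeta(x+d)-\zeta(x)$. Then $|\psi'|\asymp\eta$, where $\eta=|d|/A$ satisfies $A^{-3/5}\le\eta\ll\delta$. We must estimate the measure of the set where $z\in Z$ and $z+\psi(z)\in Z$.

Fix $z_0\in Z\cap[0,1)$. For integers $n$, the numbers $z_0+\psi(z_0+n)$ form a monotone sequence with steps $\asymp\eta$. They lie in an interval of length $O(\eta A^{3/5})$, and $\eta A^{3/5}\ge1$. In this interval $Z$ is covered by $O(\eta A^{3/5}\theta/\delta)$ intervals of length $\delta$, each containing $O(\delta/\eta)$ terms of the sequence. So $O(\theta A^{3/5})$ terms lie in $Z$. Integrating over $z_0$ gives (\ref{overlap}).

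For $f$ supported in $\Omega$ we have
\[
\|f*f\|_2^2=\int\Big|\int f(x+y)\overline{f(x)}\,dx\Big|^2dy.
\]
By Cauchy--Schwarz and (\ref{overlap}), the range $|y|\ge A^{2/5}$ contributes $O(\theta^2A^{3/5}\|f\|_2^4)$. The rest contributes at most $2A^{2/5}\|f\|_2^4$, and $A^{2/5}\le\theta^2A^{3/5}$.
\end{proof}

\section{Fourier analysis on hyperbolic surfaces}
From now on $\tau$ is large and $T=\log\tau$.

\subsection{Geodesic circles}
Let $G=PSL(2,\R)$. We use the elements
\[
n(x):z\mapsto z+x,\quad \bar n(y):z\mapsto\frac z{yz+1},\quad a(\lambda):z\mapsto\lambda z,\quad S:z\mapsto-\frac1z.
\]
Note that $n(x)a(\lambda)=a(\lambda)n(x/\lambda)$ and $\bar n(y)a(\lambda)=a(\lambda)\bar n(\lambda y)$. Functions on $Y$ are lifted to $\GG$ by $g\mapsto g(i)$, and Haar measure is normalized so that integrals are preserved.

The principal series representation acts on $L^2(\R)$ by
\[
\pi(g)v(q)=|(g^{-1})'(q)|^{1/2+i\tau}v(g^{-1}q).
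\]
It is unitary and irreducible. The functions
\[
e_m(q)=\pi^{-1/2}(1+q^2)^{-1/2-i\tau}e^{2im\arctan q},\qquad m\in\mathbb{Z},
\]
form an orthonormal basis and transform by distinct characters under the rotations about $i$. They satisfy
\[
\mathcal De_m=me_m,\qquad\text{where}\quad 2i\mathcal D=(1+q^2)\partial_q+(1+2i\tau)q.
\]
Since $\phi$ and $e_0$ have the same spherical function, there is a linear isometry $v\mapsto F_v$ from $L^2(\R)$ into $L^2(\GG)$ with
\[
F_{e_0}=\phi,\qquad F_{\pi(h)v}(g)=F_v(gh).
\]
Put $b_m=F_{e_m}$. The identity
\[
\phi(gh)=\sum_mb_m(g)\langle\pi(h)e_0,e_m\rangle
\]
is the Fourier expansion of $\phi$ on the geodesic circles about $g(i)$. Thus, up to unimodular factors, the $b_m(g)$ are the coefficients studied in \cite[\S3]{Ju}. Each $b_m$ has norm $1$ in $L^2(\GG)$.

Write $v_\delta(q)=\delta^{-1/2}v(q/\delta)$, and fix $\chi\in C_c^\infty(-1,1)$ with $\|\chi\|_2=1$. Define probability measures on $\GG$ by
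\[
dP_t=|F_{\chi_\delta}(g)|^2dg,\qquad\delta=e^{-t}.
\]
If $g$ has law $P_t$, then $ga(e^s)$ has law $P_{t+s}$.

\begin{lem}\label{marginal}
If $f\ge0$ is a $1$-Lipschitz function on $Y$ and $0\le t\le T$, then
\[
\int f\,dP_t=\int_Yf|\phi|^2dA+O(e^{-t}+e^{t-T}).
\]
\end{lem}
\begin{proof}
By monotone approximation we may assume that $f$ has compact support. The raising operator $E$ is a fixed left invariant complex vector field with
\[
Eb_m=c_mb_{m+1},\qquad \bar Eb_{m+1}=-\bar c_mb_m,\qquad|c_m|=|\tfrac12+m+i\tau|\ge\tau.
\]
Hence $E(b_m\overline{b_{m+1}})=c_m(|b_{m+1}|^2-|b_m|^2)$. Integrating by parts against $f$ and summing over consecutive indices, we get
\[
\int f|b_m|^2dg=\int_Yf|\phi|^2dA+O(|m|/\tau).
\]
Since $f$ is invariant under rotations on the right,
\[
\int f|F_v|^2dg=\sum_m|\langle v,e_m\rangle|^2\int f|b_m|^2dg.
\]
For a unit vector $v$ the total error is thus $O(\|\mathcal Dv\|_2/\tau)$. Finally, $\|\mathcal D\chi_\delta\|_2\ll\delta^{-1}+\tau\delta$.
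\end{proof}

\subsection{Horocycles}
Fix a Schwartz function $v$ and $w\in C_c^\infty(\R)$. For $0<\delta<1$ put
\begin{equation}\label{pair}
u_g(x)=w(x)F_{v_\delta}(gn(x)),\qquad
\tilde u_g(\xi)=\widehat{v_\delta}(-\xi)\,F_w\big(g\bar n(\xi/2\tau)\big).
\end{equation}

\begin{lem}\label{fourier}
We have
\[
\int_{\GG}\|\widehat{u_g}-\tilde u_g\|_2^2\,dg\ll_{v,w}\delta^2+\delta^{-2}\tau^{-1}.
\]
\end{lem}
\begin{proof}
By linearity, $\widehat{u_g}(\xi)=F_{V_\xi}(g)$, where
\[
V_\xi(q)=(2\pi)^{-1/2}e^{i\xi q}\int v_\delta(s)w(q-s)e^{-i\xi s}ds.
\]
As $v\mapsto F_v$ is an isometry, it suffices to compare $V_\xi$ with $\widehat{v_\delta}(-\xi)\pi(\bar n(\xi/2\tau))w$ in $L^2(dq\,d\xi)$. By Plancherel's theorem, the squared distance from $V_\xi$ to $\widehat{v_\delta}(-\xi)e^{i\xi q}w(q)$ is
\[
\int|v_\delta(s)|^2\|w(\cdot-s)-w\|_2^2\,ds\ll\delta^2.
\]
Next, $\pi(\bar n(y))w(q)=|1-yq|^{-1-2i\tau}w(q/(1-yq))$. Taylor's formula gives
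\begin{equation}\label{modulation}
\|\pi(\bar n(\xi/2\tau))w-e^{i\xi q}w\|_2\ll_w\min\{1,(1+\xi^2)/\tau\}.
\end{equation}
The square of this, integrated against $|\widehat{v_\delta}(-\xi)|^2d\xi$, is $O(\delta^{-2}\tau^{-1})$.
\end{proof}

\subsection{Cusps}
Scale each cusp so that its stabilizer is generated by $z\mapsto z+1$. By Shimizu's lemma, the regions $\{y>1\}$ lift to a $\Gamma$-invariant family of disjoint open horodiscs. Define the height $H$ to be $\log y$ in these regions and $0$ elsewhere. It is a proper $1$-Lipschitz function on $Y$. Since $\phi$ has no constant terms, Wirtinger's inequality on closed horocycles gives
\begin{equation}\label{cuspidal}
\int_Ye^{2H}|\phi|^2dA\ll1+\int_Y|\nabla\phi|^2dA\ll\tau^2.
\end{equation}

Given $g\in G$, pull the horodiscs back by $g$. In a disc tangent to $\R$ at $p$, of Euclidean diameter $d_p$, we have
\begin{equation}\label{height}
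H(gz)=\log\frac{d_p\operatorname{Im}z}{|z-p|^2}.
\end{equation}
Disjointness gives $|p-p'|^2\ge d_pd_{p'}$ for $p\ne p'$. The map $\zeta(z)=d_p/(p-z)$ sends this disc to $\{\operatorname{Im}\zeta>1\}$, and it sends the whole family to a $1$-periodic family. It multiplies the diameter of the disc at $p'\neq p$ by $|\zeta'(p')|$.

Now suppose that Theorem \ref{main} is false. The eigenfunctions with bounded eigenvalue span a finite dimensional space of analytic functions. So there is a sequence of eigenfunctions along which
\begin{equation}\label{contra}
\tau\to\infty,\qquad\int_\omega|\phi|^2dA\to0,\qquad|\phi|^2dA\to\mu\ \text{ vaguely}.
\end{equation}
All limits below are taken along this sequence. Put $m_0=\mu(Y)\in[0,1]$. We exclude $m_0=0$ in Section \ref{complete} and $m_0>0$ in Section \ref{partial}.

\section{Excursions}\label{excursions}
In this section and the next, $W=0.49T$ and $\delta=e^{-W}$. For $g\in G$ and $x\in\R$ put
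\[
h(s)=H\big(g(x+ie^{-s})\big),\qquad s\in\R.
\]
We discard the null set of $(g,x)$ for which $g(\infty)$ or $g(x)$ is a cusp. An \emph{excursion} is a component of $\{h>0\}$. If it takes place in the disc at $p$, set
\[
\alpha=-\log d_p,\qquad\sigma=-\log|x-p|,\qquad L=\sigma-\alpha,\qquad\beta=\sigma+L.
\]
By (\ref{height}), during the excursion
\begin{equation}\label{tent}
h(s)=L-\log\big(2\cosh(s-\sigma)\big)=\min\{s-\alpha,\beta-s\}-\log(1+e^{-2|s-\sigma|}).
\end{equation}

Fix $R\ge100$ and call the excursion \emph{long} if $L\ge R$. A long excursion contains $[\alpha+1,\beta-1]$ and lies in $[\alpha,\beta]$. We call $[\alpha,\sigma]$ its \emph{ascent}. It is \emph{useful} if also $L\le0.6T$ and $0.36T\le\beta\le0.43T$.

Let $\cL$ be the sum of $L$ over the useful excursions, and let $c$ be the measure of $\{s\in[0,W]:h(s)\le R\}$. Define two functions of $(g,x)$ by
\[
\cB=\frac{W+h(0)-h(W)}2+c,\qquad\cA=\cB+c-\frac{\cL}{80}.
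\]

\begin{lem}\label{count}
Given $\epsilon>0$, there is an $R$ such that the following holds for large $T$. For all $g$, all $a\in\R$ and all intervals $I_0$ of length $2$,
\[
|\{x\in I_0:\cB\le a\}|\le\delta e^{a+\epsilon T},\qquad
K(\{x\in I_0:\cA\le a\},\delta)\le e^{a+\epsilon T}.
\]
\end{lem}
\begin{proof}
\emph{Types.} At most $J=T/R+2$ long excursions have $[\alpha,\beta]\cap[0,W]\ne\emptyset$. List their parameters in order, $\alpha_1<\sigma_1<\alpha_2<\cdots$. Truncate each to $[-2T,2T]$ and take its integer part. We call the resulting sequence the type of $x$. There are $\exp O(TR^{-1}\log R+\log T)$ types.

Fix $x_0\in I_0$, and let $X$ be the set of $x\in I_0$ of the same type. Below, all excursion data refer to $x_0$. By Lemma \ref{energy}(2), it suffices to prove
\begin{equation}\label{onetype}
|X|\le\delta e^{\cB+O(J)},\qquad K(X,\delta)\le e^{\cA+O(J)},
\end{equation}
with absolute implied constants.

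\emph{Ascents.} For $[s,s']\subset[0,W]$, let $U[s,s']$ be the measure of the part covered by ascents. Let $c[s,s']$ be the measure of the part where $h\le R$, and let $J[s,s']$ be the number of long excursions with $[\alpha,\beta]$ meeting $[s,s']$. The function $(1+h')/2$ takes values in $[0,1]$. By (\ref{tent}), its integral over the descending half of an excursion is less than $1$. Hence
\begin{equation}\label{ascent}
\frac{s'-s+h(s')-h(s)}2\le U[s,s']+c[s,s']+J[s,s'].
\end{equation}

If $[u,v]\subset[0,W]$ lies in an ascent, then the definition of the type shows that
\begin{equation}\label{near}
\text{every $x\in X$ is within $e^{1-v}$ of a point $p$ with $d_p\ge e^{-u-1}$.}
\end{equation}
Such points $p$ are at least $e^{-u-1}$ apart. So the part of $X$ in an interval of length $e^{-u}$ is covered by $O(1)$ intervals of length $e^{-v}$. For any other $[u,v]$, $O(e^{v-u})$ intervals suffice. Multiplying these bounds, we see that the part of $X$ in an interval of length $e^{-s}$ is covered by
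\begin{equation}\label{cover}
\exp\big(s'-s-U[s,s']+O(1+J[s,s'])\big)
\end{equation}
intervals of length $e^{-s'}$. Taking $[s,s']=[0,W]$ and using (\ref{ascent}) gives the first half of (\ref{onetype}).

\emph{Blocks.} To a useful excursion we attach the block
\[
[s,s']=[\beta-0.6L,\ \beta+0.1L]\subset[0,W].
\]
We claim that for every interval $I$ of length $e^{-s}$,
\begin{equation}\label{block}
K(X\cap I,e^{-s'})\le\exp\big(s'-s-2U[\beta,s']+O(1+J[s,s'])\big).
\end{equation}
For $x\in X\cap I$, the points $x+ie^{-s}$ are within distance $1$ of each other and have height greater than $2$. So they lie in a single disc, tangent at $p$ say. We have $|x-p|\asymp e^{L-\beta}$ and $d_p\asymp e^{2L-\beta}$. Put $\zeta(x)=d_p/(p-x)$. Within distance $e^{1-\beta}$ of $I$,
\[
|\zeta'|\asymp e^\beta,\qquad|\zeta''|\asymp e^{2\beta-L}.
\]
Let $[u,v]$ be the intersection of an ascent with $[\beta,s']$. By (\ref{near}), each point of $\zeta(X\cap I)$ is within $O(e^{\beta-v})$ of the base point of a disc of the periodic family with diameter $\gg e^{\beta-u}$. Let $Z$ be the set of all real numbers having this property for every such $[u,v]$.

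The set $Z$ is $1$-periodic and contains $\zeta(X\cap I)$. The argument for (\ref{cover}) covers it modulo $1$ by $\theta e^{0.1L}$ intervals of length $e^{-0.1L}$, where
\[
\theta=\exp\big(-U[\beta,s']+C(1+J[s,s'])\big)\ge e^{-0.1L}
\]
and $C$ is absolute. Dilate $x$ by $e^\beta$ and apply Lemma \ref{curved} with $A=e^L$. This gives (\ref{block}).

\emph{Conclusion.} The blocks contain the disjoint intervals $[\beta-0.6L,\beta-1]$, so their union has measure at least $0.6\cL-J$. By Vitali's lemma we can select disjoint blocks whose total length is at least a third of this. The selected blocks then satisfy $\sum L\ge\frac27\cL-J$. Since $h(\beta)\le1$, (\ref{ascent}) gives
\[
\sum U[\beta,\beta+0.1L]\ge\sum\frac L{20}-c-O(J)\ge\frac{\cL}{80}-c-O(J).
\]
Cut $[0,W]$ at the endpoints of the selected blocks, and apply Lemma \ref{energy}(3) at each cut. On the blocks use (\ref{block}), noting that $U[s,s']\le U[\beta,s']+2$. On the other pieces use (\ref{cover}) and Lemma \ref{energy}(1). We obtain
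\[
\log K(X,\delta)\le W-U[0,W]-\frac{\cL}{80}+c+O(J).
\]
By (\ref{ascent}), the right side is at most $\cA+O(J)$.
\end{proof}

\section{Complete escape of mass}\label{complete}
Assume $m_0=0$. Take $\epsilon=10^{-8}$ and fix $R$ as in Lemma \ref{count}. In (\ref{pair}) take $v=w=\chi$ and $\delta=\tau^{-0.49}$, so that the error in Lemma \ref{fourier} tends to $0$. Consider the probability measures
\[
d\PP=|u_g(x)|^2dg\,dx,\qquad d\PP'=|\tilde u_g(\xi)|^2dg\,d\xi
\]
on $\GG\times\R$, with expectations $\EE$ and $\EE'$. We call an event \emph{likely} if its probability tends to $1$.

Under $\PP$, the variable $h(s)$ is distributed as $H$ is under $P_{W-s}$. Under $\PP'$, the variable
\[
k(t)=H\big(g\bar n(\xi/2\tau)(ie^t)\big)
\]
is distributed as $H$ is under $P_t$. Put $g'=ga(\tau\delta)S$ and $x'=-\delta\xi/2$. Then
\[
k(T-W+s)=H\big(g'(x'+ie^{-s})\big).
\]
Let $c'$ and $\cB'$ be the values of $c$ and $\cB$ at $(g',x')$. Apply Lemma \ref{marginal} to $(R+1-H)_+$ and to $H$. Since $m_0=0$, we get
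\begin{equation}\label{means}
\EE c,\ \EE'c'=o(T),\qquad\EE\cB,\ \EE'\cB'=W/2+o(T).
\end{equation}

\begin{lem}\label{exclusion}
Uniformly for measurable real functions $a,b$ on $\GG$ with $a+b\le W-4\epsilon T$,
\[
\PP(\cA\le a(g))+\PP'(\cB'\le b(g))\le1+o(1).
\]
\end{lem}
\begin{proof}
Let $X_g=\{x\in[-1,1]:\cA\le a(g)\}$ and $Z_g=\{\xi:|x'|\le T,\ \cB'\le b(g)\}$. Lemma \ref{count} gives $|Z_g|\le e^{b(g)+2\epsilon T}$, and therefore $\delta|Z_g|K(X_g,\delta)\le e^{-\epsilon T}$. Split $u_g$ into its parts on and off $X_g$. Lemma \ref{fourier}, Lemma \ref{energy}(4) and Parseval's theorem give
\[
\PP'(\xi\in Z_g)^{1/2}\le o(1)+e^{-\epsilon T/4}+\PP(x\notin X_g)^{1/2}.
\]
The law of $x'$ does not depend on $\tau$, so $|x'|\le T$ is likely.
\end{proof}

\begin{lem}\label{high}
Uniformly for $0\le t\le T$, we have $P_t(H>0.56T)=o(1)$.
\end{lem}
\begin{proof}
In Lemma \ref{exclusion} take
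\[
a=\frac{W+H(g)}2+0.002T,\qquad b=\frac{W-H(g)}2-0.004T.
\]
Since $h(0)\le H(g)+1$, the event $\cA\le a$ is likely by (\ref{means}). Hence $\cB'>b$ is likely. So is $|k(0)-H(g)|\le1$. Using (\ref{means}) again, and then (\ref{cuspidal}) with Lemma \ref{marginal}, we see that the inequalities
\begin{equation}\label{likely}
k(T)\le k(0)+k(0.51T)+0.01T,\qquad k(T)\le1.01T
\end{equation}
are likely.

Suppose that (\ref{likely}) holds and that $k(T)>0.55T$. Let $[\alpha,\sigma]$ be the ascent, in the variable $t$, of the excursion containing $T$. If $\sigma\ge0.99T$, then (\ref{tent}) gives
\[
0.98T-\alpha-1\le k(T)\le T-\alpha.
\]
It follows that $-0.03T-1\le\alpha<0.45T$. Hence $k(0.51T)\le0.51T-\alpha$ and $k(0)\le|\alpha|+1\le0.45T+1$. These bounds contradict (\ref{likely}). Thus $\sigma<0.99T$, and so $k(0.99T)\ge k(T)+0.01T-1$.

Now consider
\[
(k(0.99T)-0.55T)_+-(k(T)-0.55T)_+.
\]
Its mean is $O(1)$ by Lemma \ref{marginal}. It is always at least $-0.01T$, and it is nonnegative when $k(T)\le0.55T$. In the situation just considered it is at least $0.01T-1$. Therefore $P_T(H>0.55T)=o(1)$. To pass to other $t$, apply Lemma \ref{marginal} to $\min\{(H-0.55T)_+,0.01T\}$.
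\end{proof}

\begin{lem}\label{useful}
For large $\tau$ we have $\EE\cL\ge3\cdot10^{-5}T$.
\end{lem}
\begin{proof}
Let $\mathcal E$ be the event that $h$ vanishes somewhere in $[0.39T,0.41T]$. Put $f(s)=(T-h(s))_+^2$ and
\[
\Delta=f(0.41T)+f(0.39T)-2f(0.4T).
\]
Lemma \ref{marginal} gives $\EE\Delta=O(T)$, and we always have $\Delta\ge-0.04T^2$. Suppose that $\mathcal E$ fails and that $h(0.4T)\le0.56T$. Then by (\ref{tent}),
\[
f''=2\tanh^2(s-\sigma)+2(T-h)\operatorname{sech}^2(s-\sigma)\ge2
\]
on $[0.39T,0.41T]$, so $\Delta\ge2\cdot10^{-4}T^2$. Together with Lemma \ref{high}, this gives $\PP(\mathcal E)\ge1/201-o(1)$.

Suppose that $\mathcal E$ occurs and that $c\le0.005T$; the latter is likely. Consider the long excursions meeting $[0.37T,0.39T]$. They satisfy $\sum2L\ge0.015T$ and $0.37T\le\beta\le0.41T+1$. If one of them has $L>0.6T$, choose a multiple $s$ of $0.01T$ with $0.57T\le\beta-s\le0.58T$. Then $-0.21T\le s\le0$ and $h(s)>0.56T$. By Lemma \ref{high} this has probability $o(1)$. Otherwise all these excursions are useful, and $\cL\ge0.0075T$.
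\end{proof}

Finally, take $a$ constant and $b=W-4\epsilon T-a$ in Lemma \ref{exclusion}. This gives
\[
\PP'(W-4\epsilon T-\cB'\ge a)\le\PP(\cA>a)+o(1).
\]
Both random variables take values in $[-3T,3T]$. Integrating in $a$ over this interval, we find
\[
W-4\epsilon T\le\EE\cA+\EE'\cB'+o(T).
\]
By (\ref{means}), it follows that $\EE\cL\le320\epsilon T+o(T)$. This contradicts Lemma \ref{useful}, so $m_0\neq0$.

\section{Partial escape of mass}\label{partial}
Assume now that $0<m_0\le1$. Choose $M=M(\tau)\to\infty$ so slowly that the masses of $|\phi|^2dA$ on $\{H>M\}$ and on $\{H>3M\}$ both tend to $1-m_0$.

Call $g$ a \emph{summit} if $H(g)>0$ and $t\mapsto H(g(ie^t))$ has a critical point at $0$. By (\ref{height}), this means that the disc containing $i$ has $|p|=1$. Fix an open ball $B$ with closure in $\omega$, and put
\[
\cO=\{g:g(i)\in B\}\cup\{g:g\text{ is a summit and }H(g)>M\}\subset\GG.
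\]
Note that $\cO S=\cO$. We write $\cO(r)$ for the $r$-neighborhood of $\cO$ in a metric induced by a left invariant Riemannian metric on $G$. The first lemma says that the neighborhood of $\cO$ carries no mass in the limit.

\begin{lem}\label{holes}
There are $r,\rho>0$ with the following property. If $w$ and $\hat v$ are fixed elements of $C_c^\infty(-\rho,\rho)$, then
\[
\int_{\cO(r)}|F_w(g)|^2dg\to0,\qquad\int_{\cO(r)}|F_v(ga(1/\tau))|^2dg\to0.
\]
Moreover, $n(x)$ and $\bar n(x)$ are at distance less than $r$ from the identity for $|x|\le\rho$.
\end{lem}
\begin{proof}
The function $Q(g)=2H(g)-H(ga(e))-H(ga(1/e))$ is Lipschitz. It equals $2\log\cosh1>0.8$ at the summits in $\cO$. Let $B'$ be a slightly larger ball than $B$, with closure in $\omega$. For small fixed $r$,
\[
\cO(3r)\subset\{g(i)\in B'\}\cup\{H>M-1,\ Q>1/2\}.
\]
We claim that
\begin{equation}\label{small}
P_t(\cO(3r))\to0\qquad\text{for }t=T/4\text{ and }t=3T/4.
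\end{equation}
The first set has mass $o(1)$ by (\ref{contra}) and Lemma \ref{marginal}. For the second, let $\Psi$ vanish on $[0,1]$, with $\Psi'$ increasing linearly from $0$ to $1$ on $[1,M-2]$ and equal to $1$ afterwards. Along a geodesic, $H$ is concave during each excursion. So the second derivative of $\Psi(H)$ is at most $1/(M-3)$, and therefore
\[
\Psi(H(ga(e)))+\Psi(H(ga(1/e)))-2\Psi(H(g))\le\frac1{M-3}
\]
for all $g$. On the second set the left side equals $-Q<-1/2$. Its mean under $P_t$ is $o(1)$ by Lemma \ref{marginal}. This proves (\ref{small}).

Choose $\rho$ as in the last assertion of the lemma, and let $\delta=\tau^{-1/4}$. By Lemma \ref{fourier} and Parseval's theorem, for every measurable $\cU\subset\GG$,
\begin{equation}\label{parseval}
\int_\cU\|u_g\|_2^2\,dg=\int_\cU\|\tilde u_g\|_2^2\,dg+o(1).
\end{equation}

First use the pair $(\chi,w)$ in (\ref{pair}), with $\cU=\cO(2r)$. The left side of (\ref{parseval}) is at most $\|w\|_2^2P_{T/4}(\cO(3r))$. For $|\xi|\le\rho\tau$ we have $\cO(r)\subset\cU\bar n(\xi/2\tau)$. So the integral on the right is at least $(1-o(1))\int_{\cO(r)}|F_w|^2dg$. This gives the first limit.

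Next use the pair $(v,\chi)$, with $\cU=\{g:ga(\tau\delta)\in\cO(2r)\}$. On the support of $\tilde u_g$ we have $|\delta\xi|\le\rho$. For $g\in\cU$ it follows that
\[
g\bar n(\xi/2\tau)a(\tau\delta)=ga(\tau\delta)\bar n(\delta\xi/2)\in\cO(3r).
\]
So the integral on the right is at most $\|v\|_2^2P_{3T/4}(\cO(3r))$. For $|x|\le1$ and large $\tau$, the set $\cU n(x)$ contains every $g$ with $ga(\tau\delta)\in\cO(r)$. So the left side is at least
\[
\int_{ga(\tau\delta)\in\cO(r)}|F_{v_\delta}(g)|^2dg=\int_{\cO(r)}|F_v(ga(1/\tau))|^2dg.\qedhere
\]
\end{proof}

The second lemma says that more than half of the horocycle arcs meet $\cO$. Put
\begin{align*}
\mathcal G&=\{g:gn(x)\in\cO\text{ for some }|x|\le\ell\},\\
\mathcal G'&=\{g:g\bar n(y)\in\cO\text{ for some }|y|\le\ell\}.
\end{align*}

\begin{lem}\label{half}
There are $\ell$ and $t_0$ such that, for large $\tau$ and $t_0\le t\le T-t_0$, both $P_t(\mathcal G)$ and $P_t(\mathcal G')$ are at least $\frac12+\frac{m_0}4$.
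\end{lem}
\begin{proof}
Fix a small $\eta>0$. We will apply Lemma \ref{marginal} at times a bounded distance from $t$. We choose $t_0$ last, so that its error term is less than $\eta$ each time.

We begin with the compact part. Choose $A$ with $\mu(H<A-1)>m_0-\eta$. Then $P_t(H\le A)\ge m_0-O(\eta)$. The sets
\[
\mathcal K_\ell=\{g:H(g)\le A,\ g(x+i)\notin B\text{ for all }|x|\le\ell\}
\]
are compact and decrease with $\ell$. Let $g$ belong to all of them. Every horocycle orbit in $\GG$ is dense or periodic \cite{He}, so the orbit $gn(\R)$ is periodic. Its length is at least $e^{-A}$. The length is also bounded above, since long closed horocycles become equidistributed \cite{Sa}. Hence there is an $A'$, independent of $g$, such that
\[
|H(g(ie^s))-s|\le A'\qquad\text{for all }s>A'.
\]
Fix $s>A'$ with $\mu(H>s-A'-3)<\eta$. By compactness, if $\ell$ is large, then $|H(g(ie^s))-s|<A'+1$ on $\mathcal K_\ell$. Therefore
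\[
P_t(\mathcal K_\ell)\le P_{t+s}(|H-s|<A'+1)=O(\eta),
\]
and $P_t(\mathcal G\cap\{H\le A\})\ge m_0-O(\eta)$.

We turn to the cusps. By the choice of $M$,
\[
P_t(|H-2M|\le1)=O(\eta),\qquad P_t(H>2M+1)=1-m_0+O(\eta).
\]
For $g$ with $H(g)>2M+1$, let $p$ be the base point of the disc containing $i$. Split $\{H>2M+1\}$ into the part $\mathcal V_+$ where $|p|\le\eta^{-1/2}$ and the remaining part $\mathcal V_-$. The function
\[
(H(g(i/e))-2M)_+-(H(g(i))-2M)_+
\]
has mean $O(\eta)$. It is at most $1$, and it vanishes where $H<2M-1$. By (\ref{height}) it is at most $-1+\eta$ on $\mathcal V_-$. Hence $P_t(\mathcal V_+)\ge P_t(\mathcal V_-)-O(\eta)$, and so
\[
P_t(\mathcal V_+)\ge\frac{1-m_0}2-O(\eta).
\]
If $g\in\mathcal V_+$, then $gn(p+1)$ is a summit of height $\log(d_p/2)\ge H(g)-\log2>M$. Thus $\mathcal V_+\subset\mathcal G$ once $\ell\ge\eta^{-1/2}+1$.

Adding the two parts gives $P_t(\mathcal G)\ge\frac12+\frac{m_0}2-O(\eta)$, with an absolute implied constant. This argument used only the distribution in $Y$ of each point $g(ie^s)$. Since $gS(ie^s)=g(ie^{-s})$ and $\mathcal G'=\mathcal GS$, it applies equally to $\mathcal G'$.
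\end{proof}

We can now construct the distribution. Choose $g$ at random with law $P_0=|F_\chi|^2dg$, and write $\EE$ for the expectation. Put
\[
D(v)=\frac{F_v(g)}{F_\chi(g)},\qquad v\in L^2(\R).
\]
Then $D(\chi)=1$, and for every measurable $\cU$,
\begin{equation}\label{palm}
\EE\big[1_\cU|D(v)|^2\big]\le\int_\cU|F_v|^2dg\le\|v\|_2^2.
\end{equation}
Let $\psi_0,\psi_1,\dots$ be the Hermite functions. Let $\mathcal H$ be the Hilbert space of tempered distributions with $\sum(1+n)^{-4}|D(\psi_n)|^2<\infty$. By (\ref{palm}),
\[
\EE\sum_n(1+n)^{-2}|D(\psi_n)|^2\ll1.
\]
So the numbers $D(\psi_n)$ define a random element of $\mathcal H$, whose laws form a tight family. Its value on any given Schwartz function $v$ is almost surely $D(v)$.

Let $\Lambda$ be the finite set $\rho\mathbb{Z}\cap[-\ell-\rho,\ell+\rho]$. For integers $k\ge t_0$ define the random sets
\begin{align*}
A_k&=\{x\in\Lambda:ga(e^k)n(x)\in\cO(r)\},\\
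B_k&=\{y\in\Lambda:ga(\tau e^{-k})\bar n(y)\in\cO(r)\}.
\end{align*}
The points $ga(e^k)$ and $ga(\tau e^{-k})$ have laws $P_k$ and $P_{T-k}$. By Lemma \ref{half}, for fixed $k$ and large $\tau$,
\begin{equation}\label{both}
\operatorname{Prob}(A_k\ne\emptyset\text{ and }B_k\ne\emptyset)\ge m_0/2.
\end{equation}

Let $w$ and $v$ be as in Lemma \ref{holes}, and fix $k$ and $x,y\in\Lambda$. The vector $\pi(a(e^k)n(x))w$ is a unimodular multiple of $e^{-k/2}w(e^{-k}q-x)$. Hence (\ref{palm}) and Lemma \ref{holes} give
\begin{equation}\label{gap1}
\EE\big[1_{x\in A_k}\,|D(w(e^{-k}q-x))|^2\big]\to0.
\end{equation}
Next,
\[
a(\tau e^{-k})\bar n(y)a(1/\tau)=a(e^{-k})\bar n(y/\tau).
\]
By (\ref{modulation}) and density, $\pi(\bar n(y/\tau))v\to e^{2iyq}v$ in $L^2$. So (\ref{palm}) and Lemma \ref{holes} also give
\begin{equation}\label{gap2}
\EE\big[1_{y\in B_k}\,|D(e^{2iye^kq}v(e^kq))|^2\big]\to0.
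\end{equation}

The variables $(D,(A_k,B_k)_k)$ take values in the product of $\mathcal H$ with countably many finite sets. By Prokhorov's theorem, a subsequence converges in law. We keep the same notation for the limit. It satisfies $D(\chi)=1$ almost surely, and it satisfies (\ref{both}) for every $k\ge t_0$. Apply (\ref{gap1}) and (\ref{gap2}) to countable dense families of $w$ and $\hat v$. Almost surely, for all $k$:
\begin{itemize}
\item[-] if $x\in A_k$, then $D$ vanishes on $e^k(x-\rho,x+\rho)$;
\item[-] if $B_k\ne\emptyset$, then $\hat D$ vanishes on an open interval.
\end{itemize}

By (\ref{both}) and Fatou's lemma, with probability at least $m_0/2$ both $A_k$ and $B_k$ are nonempty for infinitely many $k$. Since $\Lambda$ is finite, some $x$ then belongs to infinitely many $A_k$. On this event Lemma \ref{beurling} gives $D=0$, although $D(\chi)=1$.

Thus no sequence satisfies (\ref{contra}), and Theorem \ref{main} follows.\qed

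\end{document}
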